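\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}

\title{The limit law of the min mean-weight cycle\\ in an undirected random network}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Give the edges of the undirected complete graph on $n$ vertices independent exponential weights, and consider the cycle of least mean weight. Mathieu and Wilson found its limit law when its mean weight is at most $1/(en)$. On the complementary event, Ding, Sun, and Wilson showed that the relative fluctuations of the mean weight have order $\log^{-3}n$ and that the length has order $\log^3 n$. We prove that on these scales the mean weight and the length converge jointly in distribution, and that the whole point process of near-optimal cycles converges as well. The limit law has a density. The limiting weight has left tail asymptotic to $1/(2u)$ and right tail $\exp[-e^{(1+o(1))u}]$; in particular its law is not stable.
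\end{abstract}

\section{Introduction}

Optimization problems on the complete graph with independent random edge weights often have precise asymptotic answers. Examples include the minimum spanning tree \cite{frieze}, the assignment problem \cite{aldous}, and shortest paths \cite{janson99}. This paper concerns the \textit{min mean-weight cycle}, the cycle whose total weight divided by its number of edges is least. The graph is the undirected complete graph on $n$ vertices, and the weights are exponential with mean $1$. We write $W_n$ and $L_n$ for the mean weight and the length of the optimal cycle.

Mathieu and Wilson \cite{MW} found that there are two regimes. The event $nW_n\le 1/e$ has limiting probability $0.2199\ldots$, and on it they computed the limit laws of $nW_n$ and $L_n$. On the complementary, supercritical, event they proved that with high probability $enW_n\le 1+(\pi^2/2+o(1))/\log^2 n$ and $L_n\ge(2/\pi^2-o(1))\log^2n\log\log n$.

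Ding, Sun, and Wilson \cite{DSW} then identified the scales of the supercritical regime. Put
\[
A=\log n,\qquad \tau=\frac{A^3}{\pi^2},\qquad c_n=\exp\left[-1+\frac{\pi^2}{2(A+4/3)^2}\right],
\]
and
\[
\cW_n=\tau\left(\frac{nW_n}{c_n}-1\right),\qquad \cL_n=\frac{L_n}{\tau}.
\]
(The $4/3$ only shifts $\cW_n$ by a constant, up to $o(1)$, and simplifies later formulas.) By \cite[Theorem~1]{DSW}, conditional on $nW_n>1/e$, the sequences $\cW_n$ and $\log\cL_n$ are tight, and their subsequential limits have no atoms. That theorem leaves open whether there is a limit law.

We show that there is one. Conditional on $nW_n>1/e$,
\[
(\cW_n,\cL_n)\ \text{converges in distribution to a pair}\ (\cW,\cL)
\]
which has a density on $\mathbb R\times(0,\infty)$ (Theorem~\ref{thm:main}). This follows from a stronger statement, that the point process recording the weights and lengths of \textit{all} cycles on these scales converges (Theorem~\ref{thm:process}). We also determine both tails of the limiting weight (Theorem~\ref{thm:tails}): as $u\to\infty$,
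\[
\Pr[\cW<-u]=\frac1{2u}+O\left(\frac{\log u}{u^2}\right),\qquad
\Pr[\cW>u]=\exp\left[-e^{u+O(\sqrt u)}\right].
\]
The correction of order $\log^{-2}n$ and the time scale $\log^3n$ also occur for branching Brownian motion with selection \cite{BDMM,maillard}, whose fluctuations are driven by events with intensity $x^{-2}dx$. One might therefore expect $\cW$ to have a totally skewed $1$-stable (Landau) law. The two tails together rule out every stable law. We do not have a closed formula for the density of $(\cW,\cL)$. We obtain its law as a limit of the laws of optimal tours in finite Poisson networks with explicit intensities.

We start with first-moment estimates. Subtracting the critical mean from each edge weight turns a cycle into a walk, and the walk of a near-optimal cycle stays in a strip of height $\log n+O(1)$. Such cycles can overlap, and can run through their common arcs in any order and in either direction, so we do not try to approximate the cycles themselves by a Poisson process. However, each common arc must fall through nearly the whole strip. We cut every cycle near its large-scale extrema, by a rule that makes the same cuts in any two cycles sharing such an arc. An interpolation then replaces the long pieces by independent Poisson ones, and the resulting network has a limit.

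Several ingredients are borrowed. Restricting the range of the walk goes back to \cite{ding,MW}, and our bound on the quantity $\Phi$ below is a variant of the local-time condition of \cite{DSW}. The large-scale extrema are those of Neveu and Pitman \cite{NP}. The equation in the proof of Lemma~\ref{lem:slopes} is a form of the decimation equation of Le Doussal, Monthus, and Fisher \cite{LMF}. The interpolation is in the spirit of the Chen--Stein method \cite{AGG}.

Throughout, $n\to\infty$ with all other parameters fixed, and estimates are asserted for $n$ large in terms of those parameters. We write $f\lesssim g$ for $f=O(g)$.

\section{Review of the scale function}

The walks that we need have steps with density $p(\xi)=e^{-\xi-1}\mathbf 1\{\xi>-1\}$. Their behavior in a strip is described by a scale function, as for Lévy processes with one-sided jumps \cite{bertoin}. Estimates up to constant factors are given in \cite{DSW}. We need exact limits, so we give the details.

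For $\rho\ge1$, let $U=U_\rho$ vanish on $(-\infty,0)$, be continuous on $[0,\infty)$, and satisfy
\[
U(0)=1,\qquad U'(x)=U(x)-\rho\,U(x-1).
\]
Write $V=U_1$. Since $V(x)=1+\int_{x-1}^xV$ for $x\geq0$, the function $V$ is positive there. The Laplace transform of $U$ is $1/\psi$, where $\psi(\zeta)=\zeta-1+\rho e^{-\zeta}$.

When $\rho=1$, the only zero of $\psi$ with $\operatorname{Re}\zeta\ge-1$ is the double zero at $0$. Indeed such a zero $a+ib$ has $|b|\le e<\pi$, and $b\ne0$ would give $e^a=(\sin b)/b<1$ and then $b\cot b=1-a>1$, which is impossible. Hence for $\rho=e^{\omega^2/2}$ with $\omega>0$ small there are exactly two zeros in this half-plane. They are $\zeta=\omega^2/3\pm i\omega+O(\omega^3)$, and $\psi'(\zeta)=\zeta$ at each. Moving the inversion contour to $\operatorname{Re}\zeta=-1$ gives $V(x)=2x+2/3+O(e^{-x})$ and
\begin{equation}\label{eq:sine}
U(x)=\frac2\omega\,e^{\omega^2x/3}\sin\big(\omega(x+\tfrac13)\big)+O(\omega+e^{-x}),\qquad 0\le x\le 4/\omega.
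\end{equation}

For fixed real $\lambda$ we take $\rho=\rho_\lambda=e\,c_ne^{-\lambda/\tau}$, so that $\pi/\omega=A+4/3+\lambda+o(1)$. Then $U\to V$ locally uniformly, and \eqref{eq:sine} gives
\begin{equation}\label{eq:far}
U(A+z+1)\to2(\lambda-z)\qquad\text{locally uniformly in }z.
\end{equation}
If $h<\lambda$ and $H=A+h$, it also follows that $U>0$ on $[0,H+1]$, and that
\begin{equation}\label{eq:Ubound}
U(x)\lesssim\min(1+x,\ 1+\lambda-h+H-x)\qquad\text{on }[0,H],
\end{equation}
with an absolute constant.

Let $\mathsf P_\lambda$ be the measure on nonempty finite sequences of steps $(\xi_1,\dots,\xi_k)$ with density $\prod_i\rho_\lambda p(\xi_i)$. Let $G_H(x,y)$ be the density at $y$, under $\mathsf P_\lambda$, of the endpoint of a walk that starts at $x$ and stays in $[0,H]$. Let $G_H^{>N}$ be the part of $G_H$ due to walks with more than $N$ steps.

\begin{lemma}\label{lem:green}
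Let $H=A+h$ and $m=\lambda-h>0$. For $x,y\in[0,H]$,
\begin{equation}\label{eq:green}
G_H(x,y)=\rho\left[\frac{U(x)\,U(H-y)}{U(H+1)}-U(x-y-1)\right].
\end{equation}
If $m\ge1$, then with absolute constants
\begin{equation}\label{eq:bounds}
m\,G_H(x,H-y),\ \ \frac{G_H(H-x,y)}m,\ \ G_H(x,y),\ \ G_H(H-x,H-y)\ \lesssim\ (1+x)(1+y).
\end{equation}
Locally uniformly in $x,y\ge0$ and $h<\lambda$,
\begin{equation}\label{eq:cross}
G_H(x,H-y)\to\frac{V(x)V(y)}{2m},\qquad G_H(H-x,y)\to\frac{2(1+x)(1+y)}m.
\end{equation}
Finally, there are functions $\eps_N(x,y)$, decreasing to $0$ as $N\to\infty$, such that
\begin{equation}\label{eq:return}
G^{>N}_H(H-x,H-y)\to\frac{(1+x)V(y)}m+\eps_N(x,y).
\end{equation}
\end{lemma}

\begin{proof}
Let $Tf(x)=\rho\int_0^Hp(y-x)f(y)\,dy$. Integrating the equation for $e^{-x}U(x)$ gives, for $0\le a\le H+1$,
\[
(I-T)[U(\cdot-a)](x)=e^{x-H-1}U(H+1-a)-e^{x-a}\mathbf 1\{x<a\}.
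\]
The case $a=0$ shows that $TU\le(1-\delta)U$ for some $\delta>0$, so $\sum_kT^k$ converges on bounded functions. Combining the cases $a=0$ and $a=y+1$ shows that $I-T$ maps the right side of \eqref{eq:green} to $\rho\,p(y-\cdot)$. This proves \eqref{eq:green}. For \eqref{eq:bounds}, drop the negative term and use \eqref{eq:far} and \eqref{eq:Ubound}. The limits \eqref{eq:cross} follow from \eqref{eq:far} and the identity
\[
(m+1+x)(m+1+y)-m(m+2+x+y)=(1+x)(1+y).
\]
Likewise $G_H(H-x,H-y)\to(1+x)V(y)/m+V(y)-V(y-x-1)$. Formula \eqref{eq:green} also holds for $\rho=1$, and letting $H\to\infty$ there shows that $V(y)-V(y-x-1)$ is the Green's function, from $-x$ to $-y$, of the walk with $\rho=1$ in $(-\infty,0]$. The contribution of each fixed number of steps converges to the corresponding term of this Green's function, which gives \eqref{eq:return}.
\end{proof}

We also need walks that cross the strip without a large move in the opposite direction. Let $a_r(x,y;z)$ be the part of $G_{A+z}(x,A+z-y)$ due to walks that never fall by $A+r$ or more. Let $d_r(x,y;z)$ be the part of $G_{A+z}(A+z-x,y)$ due to walks that never rise by $A+r$ or more. Define
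\[
\gamma_r(z,t)=e^{\min(r,z)\,t}\sum_{j\ge0}\frac{((z-r)_+\,t)^j}{j!^2},\qquad g_r(z)=\int_0^\infty e^{-\lambda t}\gamma_r(z,t)\,dt.
\]
For $z<\lambda$ we have $g_r(z)=1/(\lambda-z)$ if $z\le r$, and $g_r(z)=e^{(z-r)/(\lambda-r)}/(\lambda-r)$ if $z\ge r$.

\begin{lemma}\label{lem:slopes}
Locally uniformly in $x,y\ge0$, $r\in\mathbb R$, and $z<\lambda$,
\[
a_r(x,y;z)\to\tfrac12V(x)V(y)\,g_r(z),\qquad d_r(x,y;z)\to2(1+x)(1+y)\,g_r(z).
\]
\end{lemma}

\begin{proof}
For $r\ge z$ this is \eqref{eq:cross}. For $r<z$, cut a walk that is counted by $a_z$ but not by $a_r$ at the two ends of its largest fall. Say that this fall has size $A+\sigma$ and starts at height $A+z'$. The walk stays below the start of the fall beforehand, stays above its end afterwards, and has no larger fall in either part. Conversely, any three pieces of this kind form a walk whose largest fall is the middle piece. Hence
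\[
a_r(x,y;z)=a_z(x,y;z)-\int_r^z\!\!\int_\sigma^z a_\sigma(x,0;z')\,d_\sigma(0,0;\sigma)\,a_\sigma(0,y;z-z'+\sigma)\,dz'\,d\sigma,
\]
and the same equation holds with $a$ and $d$ exchanged. The claimed limits satisfy both equations, because $V(0)=1$ and
\[
\frac{\partial}{\partial\sigma}g_\sigma(z)=\frac{z-\sigma}{(\lambda-\sigma)^3}\,e^{(z-\sigma)/(\lambda-\sigma)}=\int_\sigma^z g_\sigma(z')\,g_\sigma(\sigma)\,g_\sigma(z-z'+\sigma)\,dz'.
\]
Fix $r_0<z_0<\lambda$ and a bound for $x$ and $y$. Let $\delta(v)$ be the largest error in the claimed limits over $r_0\le r\le z\le z_0$ with $z-r\le v$. All the functions involved are bounded, by \eqref{eq:cross}, so $\delta(v)\le o(1)+O(1)\int_0^v\delta$. Gronwall's inequality completes the proof.
\end{proof}

\section{The expected number of light cycles}

It is convenient to join each pair of vertices by parallel edges whose weights form a rate-one Poisson process. The lightest edges form the original network. Call this multigraph $\cG$; its cycles are required to have at least three vertices, all distinct. We use the Mecke formula \cite[Chapter~4]{LP} freely: an expected sum over copies of a subgraph is the integral, against their intensity, of an expectation in which one copy has been \textit{planted}, that is, added to $\cG$.

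Fix a real number $s$, which is $0$ except in this section and in Section~\ref{sec:tails}. The \textit{excess} of an edge of weight $w$ is $nw/(c_ne^{s/\tau})-1$. For a path or cycle $P$, let $X(P)$ be the sum of its excesses, and let its \textit{duration} $t(P)$ be its length divided by $\tau$. When $s=0$, the optimal cycle minimizes $X/t$, and it has $X/t=\cW_n$ and $t=\cL_n$. A cycle is \textit{$B$-light} if $(X,t)$ lies in
\[
Q_B=[-B,B]\times[1/B,B].
\]

The excesses between two given vertices form a Poisson process of rate $\rho_{-s}/(en)$ on $(-1,\infty)$. So the expected number of paths between two given vertices with excesses in $d\xi$, each counted with weight $e^{-\lambda t}$, is at most
\begin{equation}\label{eq:count}
n^{-1}e^{X}\,\mathsf P_{\lambda-s}(d\xi),
\end{equation}
with asymptotic equality for lengths $O(\tau)$. For oriented rooted cycles the factor $n^{-1}$ becomes $1$, and for oriented paths with free endpoints it becomes $n$.

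The \textit{heights} $S_i$ along an oriented path or cycle are the partial sums of its excesses, defined up to a common additive constant. The \textit{size} of a path is $|X|$, and the path is \textit{extremal} if its heights lie between those of its endpoints. An \textit{arc} of a cycle is a subpath, or the whole cycle cut at a vertex. The \textit{span} of a cycle is the largest size of an arc.

For $H=A+h$ and $b\ge0$, let $\cC(h,b)$ be the set of cycles with span at most $H-1$ and $X\le b$. Given a root and an orientation of such a cycle, there is a unit interval of starting heights for which the heights during one turn stay in $[0,H]$. We call each such choice a \textit{lift}. Integrating \eqref{eq:count} over lifts therefore gives upper bounds on expected numbers of cycles. For a weighted graph $\Gamma$, put
\[
\Phi(\Gamma)=\sum_P\big(1+H+X(P)\big)^{-7},
\]
where the sum is over the oriented paths $P$ in $\Gamma$ with $X(P)\ge-H$, including single vertices.

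In the next two lemmas we assume $\lambda\ge0$ and $m=\lambda-s-h\ge1$. The Green's function has parameter $\lambda-s$, and the implied constants depend only on $b$.

\begin{lemma}\label{lem:first}
We have
\[
\E\sum_{C\in\cC(h,b)}t(C)\,e^{-\lambda t(C)}\lesssim\frac1m,\qquad \E\sum_{C\in\cC(h,b)}\Phi(C)\,e^{-\lambda t(C)}\lesssim1.
\]
\end{lemma}

\begin{proof}
A cycle has $\tau\,t(C)$ roots. The weighted number of rooted cycles has expectation at most $\iint_{y\le x+b}e^{y-x}G_H(x,y)\,dx\,dy$, which is $O(H^3/m)$ by \eqref{eq:bounds}. This is the first bound, and it also covers the contribution of single vertices to $\Phi$.

For any other path $P$ in $C$, root $C$ at the start of $P$ and lift it. Say that $P$ runs from height $H-y$ to height $x$, and that the cycle ends at height $H-y'$. Then $H+X(P)=x+y$ and $X(C)=y-y'$. By \eqref{eq:bounds}, the total contribution is at most
\[
\iiint_{y-y'\le b}e^{y-y'}\,\frac{G_H(H-y,x)\,G_H(x,H-y')}{(1+x+y)^7}\,dx\,dy\,dy'
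\lesssim\int_0^\infty\!\!\int_0^\infty\frac{(1+x)^2(1+y)^2}{(1+x+y)^7}\,dx\,dy,
\]
which is finite.
\end{proof}

\begin{lemma}\label{lem:overlap}
Plant a weighted graph $\Gamma$ in $\cG$, and let $\Delta\ge0$. Consider the cycles $C\in\cC(h,b)$, not contained in $\Gamma$, for which $C\cap\Gamma$ has a component $P$ with $H+X(P)\ge\Delta$. (A component may be a single vertex.) There is an absolute constant $\beta$ such that, summing over these cycles,
\[
\E\sum_Ce^{-\lambda t(C)}\lesssim e^{-\Delta/2}\sum_{j\ge1}\left(\frac{\beta e^h\,\Phi(\Gamma)}m\right)^j.
\]
\end{lemma}

\begin{proof}
Such a cycle alternates between $j$ new paths of $\cG$ and $j$ oriented paths $P_1,\dots,P_j$ of $\Gamma$. Write $\Delta_i=H+X(P_i)$; we may assume $\Delta_1\ge\Delta$. Root the cycle at the start of the new path preceding $P_1$, and lift it. Let the $i$th new path run from height $x_i$ to height $H-y_i$. By \eqref{eq:count} and \eqref{eq:bounds}, its weighted intensity is at most a constant times
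\[
\frac{e^h}m\,(1+x_i)e^{-x_i}\,(1+y_i)e^{-y_i}.
\]
Given the $P_i$, the free variables are $x_1,y_1,\dots,y_j$, and $x_{i+1}=\Delta_i-y_i\ge0$ for $1\le i\le j$, where $x_{j+1}=x_1+X(C)$ is the final height. The integral of $(1+x_1)e^{-x_1}$ over $x_1\ge\max(0,x_{j+1}-b)$ is $O((1+x_{j+1})e^{-x_{j+1}})$. After this, the integral over $y_i$ contributes at most
\[
e^{-\Delta_i}(1+\Delta_i)^3\lesssim e^{-\Delta_i/2}(1+\Delta_i)^{-7}.
\]
Now sum over $P_1,\dots,P_j$ and $j$.
\end{proof}

The next lemma shows that the restriction on the span is harmless.

\begin{lemma}\label{lem:deep}
Let $s=0$, and let $E(T,h)$ be the event that some path has $t\le T$ and $X<-(A+h)$. For each $T$, $\lim_{h\to\infty}\limsup_n\Pr[E(T,h)]=0$.
\end{lemma}

\begin{proof}
We use induction from $T$ to $T+1/2$, the case $T=0$ being trivial. Let $h\ge0$ and $h'>h+1$, and suppose that $E(T+1/2,h')$ holds but $E(T,h)$ does not. A shortest path witnessing $E(T+1/2,h')$ is extremal, and has size $A+z'$ with $h'<z'<h'+1$. Cut it when it has first fallen by more than $A+h$. The first part is extremal, has size $A+z$ with $h<z<h+1$, and has duration more than $T$. So the second part has duration less than $1/2$.

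Use $\lambda=h+2$ for the first part and $\lambda=h'+2$ for the second. By \eqref{eq:count}, the expected number of such paths is at most
\[
\iint e^{-z'}\cdot e^{(h+2)(T+1/2)}G_{A+z}(A+z,0)\cdot e^{(h'+2)/2}G_{A+z'}(z'-z,0)\,dz\,dz'.
\]
By \eqref{eq:bounds} this is $O(h'e^{-h'/2})$, with a constant depending on $T$ and $h$. Let $h'\to\infty$ and then $h\to\infty$.
\end{proof}

\section{Overlaps between light cycles}\label{sec:overlaps}

In this section and the next we take $s=0$ and fix $B\ge2$ and $h\ge0$. Implied constants may depend on $B$ and $h$. Let $\cC$ be the set of $B$-light cycles with span at most $H-1$. Since their durations lie in $[1/B,B]$, Lemma~\ref{lem:first} with $\lambda=h+1$ gives
\begin{equation}\label{eq:tight}
\E|\cC|\lesssim1,\qquad\E\sum_{C\in\cC}\Phi(C)\lesssim1.
\end{equation}

Let $K$ be large, and put $R=A-K$ and $J=K^{1/7}$. Orient a cycle of length $k$ and extend its heights to all integers by $S_{i+k}=S_i+X$. Almost surely the heights are distinct. An index $i$ is an \textit{$R$-minimum} if, on each side of $i$, the heights reach $S_i+R$ before they go below $S_i$. An \textit{$R$-maximum} is defined symmetrically. Reversing the orientation exchanges the two notions.

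We recall an elementary property of these $R$-extrema \cite{NP}. Minima and maxima alternate. The arc between consecutive extrema, called a \textit{slope}, is extremal, has size at least $R$, and contains no move of size $R$ or more in the opposite direction. Conversely, if a cycle is divided into alternately rising and falling arcs with these three properties, then these arcs are its slopes.

If $-D$ is the least excess of an arc, then the complementary arc has the greatest excess, $D+X$. The span is thus $\max(D,D+X)$. When $D$ and $D+X$ are both at least $R$, the two arcs are extremal and their ends are $R$-extrema. This happens if the span is at least $R+B$, and also whenever the cycle has $R$-extrema. In the latter case the span is therefore attained by a union of consecutive slopes.

Two cycles that separate near an extremum need not have it at exactly the same vertex. To make their cuts agree, we \textit{mark} each vertex independently with probability $q$. The \textit{joint} of an unmarked $R$-extremum is the arc from the last marked vertex before it to the first marked vertex after it. A cycle in $\cC$ is \textit{admissible} if it has $R$-extrema, they are all unmarked, and each joint has at most $\ell$ edges, each of excess at most $\ell$. Heights vary by at most $\ell^2$ within such a joint, so for large $n$ the joints are disjoint. The arcs between the joints are called \textit{links}. They are alternately rising and falling.

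An index $u$ of an oriented cycle is \textit{high} if an arc with $X\le-(A-J)$ starts at $u$. An admissible cycle is \textit{regular} if $\Phi(C)\le M$ and the following holds for both orientations:
\begin{itemize}
\item[$(*)$] if $u$ is high, $S_{u'}\ge S_u$, and all heights between $u$ and $u'$ exceed $S_u-R$, then no vertex from $u$ to $u'$ inclusive is marked.
\end{itemize}
Here $u'$ may lie on either side of $u$. If the arc that makes $u$ high ends at $v$, and $K\ge J+B$, then $S_v$ and $S_{v-k}$ are at most $S_u-R$. So in $(*)$ we always have $v-k<u'<v$.

\begin{lemma}\label{lem:regular}
Let $\eps>0$. For all sufficiently large $M$ and $K$ there are $q$ and $\ell$ such that, for large $n$, the expected number of cycles in $\cC$ that are not regular is at most $\eps$.
\end{lemma}

\begin{proof}
By \eqref{eq:tight}, the cycles with $\Phi>M$ contribute $O(1/M)$. Cycles without $R$-extrema have span less than $R+B$. They contribute $O(1/K)$, by Lemma~\ref{lem:first} with $\lambda=0$ and $B+1-K$ in place of $h$.

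Next consider cycles having a pair $u,u'$ as in the hypothesis of $(*)$ with $|u-u'|>N$. Root the cycle at the earlier of $u$ and $u'$, and lift it. The index $v$ lies in the first turn, so $S_{u'}\ge S_u\ge H-J_1$, where $J_1=J+h$. The arc between $u$ and $u'$ therefore lies in the top part of the strip, of height $H_1=R+J_1$. With $\lambda=h+1$, the expected number of these cycles is at most a constant times
\[
\iiint G^{>N}_{H_1}(H_1-x,H_1-y)\,G_H(H-y,H-x')\,dx\,dy\,dx',
\]
where $0\le x,y\le J_1$ and $|x'-x|\le B$. For the first factor $m\ge K/2$. By \eqref{eq:bounds}, \eqref{eq:return}, and dominated convergence, the upper limit as $n\to\infty$ is $O(J^6/K)$ plus a term that tends to $0$ as $N\to\infty$. Since $J^6/K=K^{-1/7}$, this is small once $K$ and then $N$ are large.

Every high vertex and every $R$-extremum is an end of an arc with $H+X\le h+K$. By \eqref{eq:tight}, the expected number of such vertices, summed over $\cC$, is $O(K^7)$. So the cycles with a mark within $N$ steps of one of them contribute $O(qNK^7)$, and we choose $q$ to make this small. Similarly, the cycles in which some $R$-extremum has no mark within $N'$ steps on one side contribute $O((1-q)^{N'}K^7)$, and we choose $N'$ to make this small.

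It remains to exclude an edge of excess more than $\ell\ge2N'$ within $N'$ steps of an $R$-extremum $u$. By reversal we may assume that $u$ is a maximum. The $N'$ edges after $u$ have excess at most $N'$, since the heights stay below $S_u$ and each step exceeds $-1$. For the edges before $u$, root the cycle at $u$. Any lift starts at a height $H-x$ with $x\le h+K$. If the last $N'$ steps are $\xi_1,\dots,\xi_{N'}$, then they start at a height $H-y$ with $|y-x-\sum\xi_i|\le B$. By \eqref{eq:bounds} the contribution is at most a constant times
\[
K^2\,\E\Big[\big(K+|\xi_1+\dots+\xi_{N'}|\big)\,\mathbf 1\{\max_i\xi_i>\ell\}\Big],
\]
where the $\xi_i$ are independent with density $p$. This tends to $0$ as $\ell\to\infty$.
\end{proof}

\begin{lemma}\label{lem:agree}
Let $C$ and $C'$ be distinct regular cycles such that every component of $C\cap C'$ has excess at most $-(A-J)$. Then every link of $C$ that has an edge in $C'$ is a link of $C'$.
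\end{lemma}

\begin{proof}
Let $P=[u,v]$ be a component, and orient both cycles along $P$. We show that the links of $C$ containing an edge of $P$ lie in $P$ and are determined by the excesses and marks on $P$. The same description then applies to $C'$.

The index $u$ is high. Consider the maximal interval around $u$ on which the heights exceed $S_u-R$. Its highest point is an $R$-maximum, and by $(*)$ there is no mark from that point to $u$. So $u$ is interior to a joint, which ends at the first marked vertex $u^+$ after $u$. By reversal, $v$ is interior to the joint of an $R$-minimum, which begins at the last marked vertex $v^-$ before $v$. The links in question are those between $u^+$ and $v^-$.

Let $i$ be an $R$-extremum between $u^+$ and $v^-$. Suppose that all heights on $[u,i]$ differ from $S_i$ by less than $R$. If $i$ is a maximum, then these heights lie in $(S_i-R,S_i]$, and $u'=i$ violates $(*)$. If $i$ is a minimum, they lie in $[S_i,S_i+R)$, and the first $u'>i$ with $S_{u'}\ge S_i+R$ violates $(*)$. So the condition defining the extremum $i$ on its left side is already met within $P$. By reversal the same is true on its right side. Thus the $R$-extrema between $u^+$ and $v^-$ can be read off from $P$, and so can their joints and the links.
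\end{proof}

\section{Poisson approximation for long light cycles}

We now replace the links by independent ones. Let $\nu$ be the intensity measure of the paths of $\cG$ that have duration at most $B$ and all excesses at most $H$. Here a path is specified by its vertices and excesses, up to reversal. The measure $\nu$ is finite for each $n$.

For $0\le\theta\le1$, \textit{switch on} each such path of $\cG$ independently with probability $\theta$. Also add an independent Poisson process of \textit{ghost} paths with intensity $(1-\theta)\nu$, each consisting of new edges. A \textit{$\theta$-cycle} is an admissible cycle of the enlarged multigraph whose joints lie in $\cG$, and each of whose links is either a whole ghost or a switched-on path of $\cG$. The $1$-cycles are the admissible cycles of $\cG$, while in a $0$-cycle all links are ghosts. Each link has total intensity $\theta\nu+(1-\theta)\nu=\nu$. So the intensity of $\theta$-cycles does not depend on $\theta$, and Lemma~\ref{lem:regular} also bounds the expected number of $\theta$-cycles that are not regular.

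\begin{lemma}\label{lem:stein}
Let $\Pi^\theta$ be the set of points $(X,t)$ of the regular $\theta$-cycles. The total variation distance between $\Pi^0$ and $\Pi^1$ is $O(K^7e^{-J/2})$, where the constant depends only on $B$, $h$, and $M$.
\end{lemma}

\begin{proof}
Let $F(\theta)=\E f(\Pi^\theta)$, where $0\le f\le1$, and regard $f$ as a function of the set $\cR$ of regular $\theta$-cycles. Plant a path $\alpha$ in $\cG$ and switch it on. This creates a set $\cR'$ of regular $\theta$-cycles that have $\alpha$ as a link, and a set $\cR''$ of regular $\theta$-cycles that use an edge of $\alpha$ but do not have $\alpha$ as a link. Switching $\alpha$ off removes exactly $\cR'$. Planting $\alpha$ as a ghost instead would create exactly $\cR'$. Russo's formula for the switches, its Poisson analogue for the ghosts \cite[Chapter~19]{LP}, and the Mecke formula give
\[
F'(\theta)=\int\E\big[f(\cR\cup\cR'\cup\cR'')-f(\cR\cup\cR'')-f(\cR\cup\cR')+f(\cR)\big]\,\nu(d\alpha).
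\]
The expression in brackets vanishes if $\cR'$ or $\cR''$ is empty. Hence
\[
|F'(\theta)|\le2\int\E\big[|\cR'|\,|\cR''|\big]\,\nu(d\alpha).
\]

To bound the right side, sum first over $C\in\cR'$ and plant all of $C$. After summing over which of its other links are ghosts, $C$ has the same intensity as in $\cG$. Each falling slope of $C$ contributes at least $(1+h+K)^{-7}$ to $\Phi(C)\le M$, so there are $O(K^7)$ choices for its link $\alpha$.

Given $C$ and $\alpha$, consider $C'\in\cR''$. By Lemma~\ref{lem:agree}, some component $P$ of $C\cap C'$ has $H+X(P)\ge J$. Each link of $C'$ that is not a link of $C$ is either switched on, which gives a factor $\theta$, or a ghost, which gives a factor $1-\theta$ and is possible only if the link shares no edge with $C$. Apart from these factors, the edges of $C'$ outside $C$ have the same intensity as in $\cG$. So the expected number of $C'$ is at most the corresponding expected number in $\cG$ with $C$ planted. Apply Lemma~\ref{lem:overlap} with $\lambda$ so large that $\beta e^hM/m\le1/2$. Since $t(C')\le B$, the expected number is $O(e^{-J/2})$. Finally use $\E|\cC|\lesssim1$ and integrate over $\theta$.
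\end{proof}

The $0$-cycles have a limit, which is described by the following finite network.

\smallskip\noindent\textit{Trees.} Consider a random rooted tree, cut off at depth $\ell$, in which the excesses of the edges from each vertex to its children form a Poisson process of rate $1/e$ on $(-1,\ell]$. Mark the non-root vertices with probability $q$. A marked vertex $v$ is an \textit{exit} if the path from the root to $v$ has an unmarked interior and has its lowest point in that interior. Let $y_v$ be the fall from the root to this lowest point, and let $x_v$ be the rise from there to $v$.

\smallskip\noindent\textit{Hubs.} These are the points $(z,\eta,\eta',t)$ of a Poisson process on $[-K-2\ell,h]\times[0,\ell]^2\times(0,B]$. The intensity of the points with $\eta\le y$ and $\eta'\le y'$ is
\begin{equation}\label{eq:hub}
q^2e^{-z}(1+y)(1+y')\,\gamma_{-K}(z+y+y',t)\,dz\,dt.
\end{equation}
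Each hub carries two independent trees. It can be \textit{crossed} between an exit $v$ of the first and an exit $v'$ of the second if $\eta\le y_v$, $\eta'\le y_{v'}$, and $z+y_v+y_{v'}\ge-K$. The \textit{value} of the crossing is $z+y_v+y_{v'}$.

\smallskip\noindent\textit{Connections.} Each pair of exits $v,v'$ in different trees is joined by an independent Poisson process of connections $(z,t)\in[-K,h]\times(0,B]$, with intensity
\begin{equation}\label{eq:conn}
\tfrac12\,e^{z-x_v-x_{v'}}V(x_v)V(x_{v'})\,\gamma_{-K}(z,t)\,dz\,dt.
\end{equation}
The \textit{value} of a connection is $z$.

\smallskip
A \textit{tour} is a closed route that alternates between connections and crossings, in either direction, of distinct hubs. We require that every alternating sum $z_i-z_{i+1}+\dots+z_j$ of an odd number of consecutive values, within one turn, is at most $h-1$. The excess $X$ of a tour is the sum of the values of its connections minus the sum of the values of its crossings. Its duration is the sum of the $t$'s of its hubs and connections. Let $\Pi^*$ be the set of points $(X,t)\in Q_B$ of tours.

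\begin{lemma}\label{lem:limit}
The set of points $(X,t)$ of the $0$-cycles converges in distribution to $\Pi^*$. Almost surely, $\Pi^*$ avoids any given Lebesgue-null set, and different tours have different ratios $X/t$.
\end{lemma}

\begin{proof}
A ghost can serve as a falling link only if it has the following properties. Its ends are marked, its duration is at most $B$, and it contains no rise of $R$ or more. Its excess is $-(A+z)$ with $-K-2\ell\le z\le h$. The amounts $\eta$ and $\eta'$ by which it goes above its start and below its end are at most $\ell$. There are $(1+o(1))q^2n^2/2$ pairs of marked vertices. So by \eqref{eq:count}, the intensity of such ghosts with $\eta\le y$ and $\eta'\le y'$, weighted by $e^{-\lambda t}$ and before $t$ is restricted, is governed by
\[
\tfrac12\,q^2e^{-z}\,d_{-K}(y,y';z+y+y')\,dz.
\]
Lemma~\ref{lem:slopes} applies for all $\lambda>h+2\ell$. By the continuity theorem for Laplace transforms, these ghosts converge to the hubs; in particular \eqref{eq:hub} does define a measure.

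The ends of these ghosts are uniformly chosen marked vertices. Their depth-$\ell$ neighborhoods in $\cG$, using edges of excess at most $\ell$, are disjoint with high probability and converge to independent copies of the tree above. The possible joints at an end are the paths from it to an exit. This is true at both ends, since reversal exchanges maxima and minima and preserves excesses.

A move of size $R$ against the direction of a slope cannot begin or end in a joint, because a joint stays within $\ell^2$ of an extreme height of the slope. Hence the conditions for crossing a hub say exactly that the ghost, extended to the extrema of its two joints, is a falling slope. The size of this slope is $A$ plus the value of the crossing. Similarly, the ghosts between exits $v$ and $v'$ that extend to a rising slope of size $A+z$ have weighted intensity governed by $e^{z-x_v-x_{v'}}a_{-K}(x_v,x_{v'};z)\,dz$. By Lemma~\ref{lem:slopes} they converge to the connections. They are independent of the falling ghosts and of $\cG$.

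The number of ghosts selected in this way is tight, and each has $O(\tau)$ uniformly chosen interior vertices. With high probability their interiors avoid one another and the trees. The $0$-cycles then correspond to the tours with $(X,t)\in Q_B$. Indeed, the condition on alternating sums is the bound on the span, and the joints contribute $o(1)$ to the duration. In the limit the variables $y_v$, $z$, and $t$ have densities, so almost surely none of the defining inequalities is an equality. This proves the convergence.

Finally, condition on the hubs, the trees, and the number of connections between each pair of exits. The connections then have independent absolutely continuous coordinates $(z,t)$. Every tour uses a connection, and of two different tours, one uses a connection that the other does not. The last two claims follow.
\end{proof}

\begin{theorem}\label{thm:process}
Let $\Pi_n$ be the point process of the pairs $(X(C),t(C))$, over all cycles $C$ of the weighted complete graph. Then $\Pi_n$ converges in distribution, in the vague topology on $\mathbb R\times(0,\infty)$, to a point process $\Pi$. The same holds for the cycles of $\cG$. For each $B$ and $\eps>0$, the restriction of $\Pi$ to $Q_B$ is within total variation distance $\eps$ of $\Pi^*$, for suitable $h,K,q,\ell$. Almost surely, $\Pi$ avoids any given null set and its points have distinct ratios $X/t$.
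\end{theorem}

\begin{proof}
Fix $B$ and $\eps$. By Lemma~\ref{lem:deep} we can choose $h$ so that all $B$-light cycles of $\cG$ belong to $\cC$, except with probability $\eps/5$. The expected number of cycles in $\cC$ that use an edge having a lighter parallel edge is $O(\tau H/n)$, so the difference between $\cG$ and the complete graph is negligible. Next choose $M$, then $K$, and then $q$ and $\ell$, so that the errors in Lemmas~\ref{lem:regular} and~\ref{lem:stein} are at most $\eps/5$. We use Lemma~\ref{lem:regular} once for $\theta=1$ and once for $\theta=0$.

For large $n$, the restriction of $\Pi_n$ to $Q_B$ is now within total variation distance $\eps$ of the process of $0$-cycles, which converges to $\Pi^*$. Since $\eps$ is arbitrary, the laws of these restrictions form a Cauchy sequence in the Prokhorov metric, and so converge. Total variation distance is lower semicontinuous under weak convergence, so the limit is within $\eps$ of $\Pi^*$. It therefore inherits the two almost-sure properties in Lemma~\ref{lem:limit}. In particular it has no points on the boundary of a smaller window, so the limits for different $B$ are consistent and define $\Pi$.
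\end{proof}

\section{Above the critical point: the limit law}

\subsection{Weight and length of the cycle}

\begin{theorem}\label{thm:main}
Almost surely, the ratio $X/t$ has a unique minimizer among the points of $\Pi$. Let $\cW$ be the minimum, and let $\cL$ be the second coordinate of the minimizer. Then $(\cW,\cL)$ has a density. For the undirected complete graph, conditional on $nW_n>1/e$, the triple $(\Pi_n,\cW_n,\cL_n)$ converges in distribution to $(\Pi,\cW,\cL)$.
\end{theorem}

\begin{proof}
We first show that the conditioning does not affect the limit of $\Pi_n$. Let $Y$ be the number of cycles of $\cG$ with length at most $k_0$ and mean weight at most $1/(en)$. Then $\E Y$ has a finite limit $\mu$. Let $f$ be a function, with values in $[0,1]$, of the points $(X,t)$ of the cycles in $\cC$.

Compute $\E[f\binom Yj]$ by planting $j$ short cycles. Collections that are not vertex-disjoint have more edges than vertices, and contribute $O(1/n)$. A disjoint collection $\Gamma$ has $\Phi(\Gamma)=O(A^{-7})$, so by Lemma~\ref{lem:overlap} with $\Delta=0$, planting it changes $\cC$ with probability $o(1)$, uniformly in $\Gamma$. Hence $\E[f\binom Yj]=\E[f]\,\mu^j/j!+o(1)$. The Bonferroni inequalities now give $\E[f;\,Y=0]=\E[f]\,\Pr[Y=0]+o(1)$.

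By \cite[Theorem~3.3]{MW}, the expected number of $k$-cycles with mean weight at most $1/(en)$ is $O(k^{-3/2})$. So the events $Y=0$ and $nW_n>1/e$ differ with probability $O(k_0^{-1/2})$, and the latter has positive limiting probability \cite[Theorem~5.1]{MW}. Letting $k_0\to\infty$ and $h\to\infty$, we conclude that $\Pi_n\to\Pi$ under the conditioning as well.

By the tightness theorem of \cite{DSW}, for each $\eps>0$ there is $B_0$ such that, for large $n$, the optimal cycle is $B_0$-light with conditional probability at least $1-\eps$. For $B\ge B_0$, the minimizer of $X/t$ over $Q_B$ is almost surely a continuous function of the point process at $\Pi$, since $\Pi$ has no ties and no boundary points. Hence with probability at least $1-\eps$, the minimizer for $\Pi$ over $Q_B$ exists and lies in $Q_{B_0}$. These events decrease with $B$, so with probability at least $1-\eps$ the global minimizer exists and lies in $Q_{B_0}$. Thus for both $\Pi_n$ and $\Pi$, the global minimizer agrees with the minimizer over $Q_{B_0}$ except with probability $\eps$, and the joint convergence follows. There is a density because $\Pi$ avoids null sets.
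\end{proof}

\subsection{Tail behavior of the weight distribution}\label{sec:tails}

We use the inequalities of Harris and Janson \cite{janson90} in the following form. Let $Z$ count the copies in $\cG$ of some family of weighted subgraphs, and let $\mu=\E Z<\infty$. When a copy $\alpha$ is planted, let $Z_\alpha$ count the other copies that share an edge with it. Then
\begin{equation}\label{eq:janson}
e^{-\mu}\le\Pr[Z=0]\le\exp[-\mu\theta(1-\kappa\theta/2)]\qquad(0\le\theta\le1),
\end{equation}
where $\kappa$ is any upper bound for all the $\E Z_\alpha$. To see this, put $F(\theta)=\E(1-\theta)^Z$. By the Mecke formula, $-F'(\theta)$ is the integral of $\E(1-\theta)^{Z+Z_\alpha}$ against the intensity of $\alpha$. It is thus at most $\mu F(\theta)$, and by Harris's inequality \cite[Chapter~20]{LP} it is at least $\mu(1-\kappa\theta)F(\theta)$.

\begin{theorem}\label{thm:tails}
As $u\to\infty$,
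\[
\Pr[\cW<-u]=\frac1{2u}+O\left(\frac{\log u}{u^2}\right),\qquad\Pr[\cW>u]=\exp\left[-e^{u+O(\sqrt u)}\right].
\]
In particular, the law of $\cW$ is not stable.
\end{theorem}

\begin{proof}
We now measure excesses with a general parameter $s$. This changes the point $(X,t)$ of a cycle to $(X-st+o(1),t)$, uniformly on compact sets. So by Theorem~\ref{thm:process},
\begin{equation}\label{eq:cdf}
\Pr[\cW\ge s]=\lim_{B\to\infty}\lim_{n\to\infty}\Pr[\text{no $B$-light cycle has }X\le0].
\end{equation}

A cycle with $X<0$ and span $A+z$ splits, at the ends of its arc of least excess, into a falling extremal arc of size $A+z$ and a rising extremal arc of size $A+z+X$. Conversely, two such arcs form a cycle that splits in this way exactly when the falling one has no rise larger than $A+z+X$. Each cycle has two orientations. By \eqref{eq:count} and Lemma~\ref{lem:slopes}, the limiting intensity of cycles in the variables $(z,X,t)$ is therefore
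\[
\tfrac12\,e^{X+st}\int_0^t\gamma_{z+X}(z,t')\,\gamma_{z+X}(z+X,t-t')\,dt'.
\]
For $r\le z$ we have $e^{rt}\le\gamma_r(z,t)\le e^{zt}$. By Lemma~\ref{lem:first}, the $B$-light cycles with very negative $z$ are negligible. Integrating over $z\le h$, we see that the limiting intensity in $(X,t)$ of the cycles with $X<0$ and span at most $A+h$ lies between
\begin{equation}\label{eq:intensity}
\tfrac12\,e^{X+(s+h+X)t}\qquad\text{and}\qquad\tfrac12\,e^{X+(s+h)t}.
\end{equation}

We first bound \eqref{eq:cdf} from below. Suppose $s+h\le-2$. A cycle with $X\le0$ either has span at most $A+h$, or contains a falling extremal path with size between $A+h$ and $A+h+1$. By \eqref{eq:count} and \eqref{eq:cross}, the expected number of such paths has upper limit at most $\int_h^{h+1}e^{-z}\,dz/(-s-z)$. Count these paths together with the $B$-light cycles of the first kind. Then \eqref{eq:janson} and \eqref{eq:intensity} give
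\[
\Pr[\cW\ge s]\ge\exp\left[-\frac{e^{-h}}{|s+h|-1}-\frac1{2|s+h|}\right].
\]
Taking $s=-u$ and $h=\log u$ gives $\Pr[\cW<-u]\le1/(2u)+O(u^{-2}\log u)$. Taking $s=u$ and $h=-u-2$ gives $\Pr[\cW\ge u]\ge\exp[-e^{u+2}-1/4]$.

For the opposite bound on the left tail, take $s=-u$, $h=-2\log u$, and $\lambda=0$, so that $m\ge u$. Let $Z$ count the $B$-light cycles in $\cC(h,0)$ with $\Phi\le u^2$. By \eqref{eq:intensity} and Lemma~\ref{lem:first}, as $n\to\infty$ and then $B\to\infty$, the lower limit of $\mu$ is at least
\[
\frac12\int_{-\infty}^0\frac{e^X\,dX}{u-h+1-X}-O(u^{-2})=\frac1{2u}-O\left(\frac{\log u}{u^2}\right).
\]
Lemma~\ref{lem:overlap} gives $\kappa=O(1/u)$. Now apply \eqref{eq:janson} with $\theta=1$.

For the opposite bound on the right tail, take $s=u=T^2$, $h=T-u$, and $\lambda=T+1$, so that $m=1$. Let $Z$ count the cycles in $\cC(h,0)$ with $X\ge-1$, $T-1\le t\le T$, and $\Phi\le e^{5T}$. Without the last condition, the limiting mean is at least $\frac12e^{u-3T}$, by \eqref{eq:intensity}. By Lemma~\ref{lem:first}, that condition removes $O(e^{\lambda T-5T})=O(e^{u-4T})$. By Lemma~\ref{lem:overlap} we can take $\kappa$ to be a large constant times $e^{\lambda T+h+5T}=e^{7T}$. Then \eqref{eq:janson} with $\theta=1/\kappa$ gives $\Pr[\cW\ge u]\le\exp[-\delta e^{u-10T}]$ for some constant $\delta>0$.

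Finally, a stable law with left tail asymptotic to $1/(2u)$ and a right tail lighter than every power has index $1$ and is totally skewed. It would satisfy $\log\E e^{\theta\cW}=\frac12\theta\log\theta+O(\theta)$ for $\theta>0$. Markov's inequality would then give $\Pr[\cW>u]\le\exp[-\delta e^{2u}]$ for some $\delta>0$, contradicting the lower bound above.
\end{proof}

\end{document}
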